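# ON THE EQUIVARIANT TAMAGAWA NUMBER CONJECTURE FOR HECKE CHARACTERS OF IMAGINARY QUADRATIC FIELDS

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Let $K$ be any imaginary quadratic field and $L/K$ any finite abelian extension, with group $G$. Let $\lambda$ be a Hecke character of $K$ of type $(a,b)$, with values in a number field $F\supset K$. We prove the following (see 2.2 for the precise form).

**Main Theorem.** *Assume one of these conditions.*

*(A) $a<0\le b$ and $a+b\neq0$. If $a+b=-1$, no twist of $L(\lambda,0)$ by a character of $G$ vanishes.*

*(B) $a,b\ge1$.*

*Then the equivariant Tamagawa number conjecture for the motive of $\lambda$ over $L$, with coefficients in $\mathcal O_F[G]$, holds at every prime $p$. In case (B), motivic cohomology is replaced by the span of Deninger's classes.*

Case (A) contains Han's range $(a,b)=(-k,j)$, $j\ge0$, $k-j>1$. The prime $p$ may be $2$ or $3$, may be inert or ramified, and may divide $\#G$.

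# CHAPTER 1

# INTRODUCTION

The class number formula ties a zeta value to the order of a finite group. When a Galois group $G$ acts, the twisted $L$-values also satisfy congruences, which reflect the $G$-module structure. Bloch and Kato [2] proposed a generalization of the first fact to all motives. Kato [18] and Burns and Flach [5] did the same for the second. At primes dividing $\#G$, their equivariant conjecture says much more than the Bloch-Kato conjecture for all the twists.

For critical Hecke characters of $K$, the first results outside the central point are due to Harrison [15] and Guo [12]. Han [13] treated $\psi^{-k}\bar\psi^{j}$ for $j\ge0$ and $k-j>1$, where $\psi$ belongs to a CM elliptic curve over $\mathbf Q$. He assumed $p\ne2,3$, and imposed a residual condition when $p$ is nonsplit. Burungale and Flach [7] treated non-zero central values of type $(-1,0)$ at all primes. These results concern maximal orders.

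For non-critical characters, Deninger [9] constructed the motivic classes. Kings [20] and Bars [1] related them to Galois cohomology, but non-vanishing of the $p$-adic regulator needs the finiteness of an $H^2$, conjectured by Jannsen [16]. Chida [8] obtained an equivariant statement assuming both this finiteness and the equivariant main conjecture for $K$.

Building on Rubin [25], Johnson-Leung and Kings [17] proved the main conjecture for $K$ character by character. They reduced the equivariant version to the vanishing of a $\mu$-invariant, known for split $p\ge5$ by Gillard [11]. Bullach and Burns [4] obtain further equivariant cases through Kolyvagin systems.

Our aim is to prove the equivariant conjecture without such hypotheses. We do not reach vanishing central values, and on the boundary $ab=0$ of the non-critical range we have only a partial result (Remark 2). The paper is arranged as follows.

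- Chapter 2 states the conjecture and the results.
- Chapter 3 proves the equivariant main conjecture for all $p$. The key step adapts the method of Sinnott [28] and Schneps [26] so that it also covers supersingular reduction.
- Chapter 4 relates twisted elliptic units to $L$-values.
- Chapter 5 shows that certain cup products of elliptic units vanish, because they are Bianchi modular symbols of non-parallel weight. The symbols are built in the manner of Sharifi and Venkatesh [27]; compare [23].
- Chapter 6 shows that a non-zero $H^2$ would force one of these cup products to be non-zero, and completes the proof. That cup products of units should generate $H^2$ is an idea of McCallum and Sharifi [24]. We use it with one auxiliary prime of Taylor-Wiles type.

# CHAPTER 2

# MOTIVES OF HECKE CHARACTERS; PRELIMINARIES

## 2.1 Notation

Fix $K\subset\bar{\mathbf Q}\subset\mathbf C$ and a prime $p$. The letter $S$ denotes a finite set of finite primes of $K$ containing those above $p$. Let $G_S$ be the Galois group of the maximal extension unramified outside $S$, and put $H^i_S(X)=H^i(G_S,X)$. We write $G_v$ for a decomposition group, $\sigma_{\mathfrak b}$ for the arithmetic Artin symbol, and $\varepsilon$ for the cyclotomic character. Let $\Gamma$ be the group of the $\mathbf Z_p^2$-extension of $K$, with tautological character $\kappa$. Let $\Phi\supset K$ be a large finite extension of $\mathbf Q_p$, with integers $\mathcal O$. An ideal $\mathfrak f$ is *rigid* if $\mathcal O_K^\times$ injects into $(\mathcal O_K/\mathfrak f)^\times$.

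From now on $F$ is a $K$-algebra which is a finite product of number fields. Let $\lambda$ be an $F^\times$-valued character of the ideals prime to a rigid ideal $\mathfrak f$, with
$$\lambda((\alpha))=\alpha^a\bar\alpha^b\quad\text{for }\alpha\equiv1\bmod\mathfrak f .$$
Conjugating $K\to F$ exchanges $a$ and $b$. Let $S$ contain the primes dividing $\mathfrak f$. We also regard $\lambda$ as the character $\sigma_{\mathfrak b}\mapsto\lambda(\mathfrak b)$ of $G_S$, with values in $F_p=F\otimes\mathbf Q_p$. It is the realization of a rank one motive $\mathcal N$. The dual motive $M$ has $L$-function $L(\lambda,s)=\sum\lambda(\mathfrak b)\mathbf N\mathfrak b^{-s}$.

Let $\mathfrak A\subset F_p$ be any $\mathbf Z_p$-order containing $\lambda(G_S)$. The setting of the abstract is obtained from the algebra $F[G]$, the character $\mathfrak b\mapsto\lambda(\mathfrak b)\sigma_{\mathfrak b}^{-1}$ and the order $\mathcal O_F[G]\otimes\mathbf Z_p$.

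## 2.2 The conjecture and the main theorem

Choose an $F$-basis $\gamma$ of the Betti realization $\mathcal N_B$. It identifies $\mathcal N_p(1)$ with $V=F_p(\lambda)(1)$. We define a free $F$-module $H$ of rank one and a map $\rho_\infty:H\to\mathcal N_B\otimes\mathbf R$.

- If $a<0\le b$, let $H=\mathrm{Fil}^0\mathcal N(1)_{dR}$, and let $\rho_\infty$ be the transpose of the period map of $M$. We have the dual exponential $\exp^*:H^1_S(V)\to H\otimes\mathbf Q_p$.
- If $a,b\ge0$ and $a+b>0$, let $H\subset H^1_{\mathcal M}(K,\mathcal N(1))$ be spanned by the Eisenstein class of 4.3. Let $\rho_\infty$ be the regulator to $\mathcal N_B\otimes\mathbf C/\mathbf R(1)$, followed by $\mathrm{Tr}_{\mathbf C/\mathbf R}$. We have the étale regulator $\rho_p:H\otimes\mathbf Q_p\to H^1_S(V)$. Here $L_S(\lambda,s)$ has a simple zero at $s=0$.

In Kato's form [18], the conjecture for $(M,\mathfrak A)$ reads as follows. In the critical case we assume that $L_S(\lambda,0)$ is invertible.

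**Conjecture 1.**

*(i) There is $\zeta\in H$ with $\rho_\infty(\zeta)=L_S^*(\lambda,0)\gamma$, where $L^*_S$ is the leading coefficient.*

*(ii) $H^0_S(V)=H^2_S(V)=0$, and $\exp^*$, respectively $\rho_p$, is bijective.*

*(iii) Under this bijection, $\zeta$ is an $\mathfrak A$-basis of $\det_{\mathfrak A}^{-1}R\Gamma(G_S,\mathfrak A(\lambda)(1))\subset H^1_S(V)$.*

Artin-Verdier duality turns this into the formulation of [5]. As in [13] and [20], the conjectural absence of further motivic classes is not part of the statement.

**Main Theorem.** *Conjecture 1 holds for all $p$, $S$ and $\mathfrak A$ in the following cases.*

*(A) $a<0\le b$, $a+b\ne0$, and $L(\lambda,0)$ is invertible.*

*(B) $a,b\ge1$.*

In (A), invertibility is automatic unless $a+b=-1$. The Euler factors $1-\lambda(v)$ are invertible because $a+b\neq0$.

**Corollary 1.** *Let $\mathcal M_{k,j}$ be the motive over $\mathbf Q$ of [13], with $j\ge0$ and $k-j>1$. Let $L/\mathbf Q$ be finite Galois with group $\mathfrak G$, and suppose $LK/K$ is abelian. Then the conjecture of [5] for $\mathcal M_{k,j}$ over $L$, with coefficients in $\mathbf Z[\mathfrak G]$, holds at all odd primes. It holds at $2$ if $\mathfrak G$ is abelian or $2$ is unramified in $K$.*

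## 2.3 Two lemmas on complexes

Let $R$ be a complete noetherian semilocal ring with finite residue fields of characteristic $p$, and $T$ a representation of $G_S$ on a finite free $R$-module. Since $K$ has no real place, $R\Gamma(G_S,T)$ is perfect in degrees $0,1,2$. It has Euler characteristic $-\operatorname{rank}T$ and commutes with base change.

**Lemma 1.** *Let $R$ be a reduced noetherian local ring with residue field $k$. Let $C$ be a perfect complex in degrees $0,1,2$ of Euler characteristic $-1$, with $H^0(C\otimes k)=0$ and $H^2(C)$ torsion. For $z\in H^1(C)$, any two of the following imply the third.*

*(a) $z$ is a basis of $\det^{-1}C$.*

*(b) $H^2(C\otimes k)=0$.*

*(c) $z$ is non-zero in $H^1(C\otimes k)$.*

*If they hold, then $C\simeq Rz[-1]$.*

*Proof.* A minimal model is $R^{d+1}\to R^d$ in degrees $1,2$, with $d=\dim H^2(C\otimes k)$. The module $\det^{-1}C$ is generated by the vector of signed maximal minors. That vector vanishes over $k$ exactly when $d>0$. ∎

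**Lemma 2.** *Let $R\to\mathcal O$ be a surjection of local rings and $C$ a perfect $R$-complex in degrees $0,1,2$. If $\#H^2(C\otimes\mathcal O)\le p^e$, then $p^eH^1(C\otimes\mathcal O)$ lifts to $H^1(C)$.*

*Proof.* Let $f:C^1\to C^2$ be the differential, and let $x\in C^1$ lift a cocycle. For a maximal square submatrix $B$ of $f$, the vector $\det(B)x-\mathrm{adj}(B)f(x)$ is a cocycle. It lifts $\det(\bar B)\bar x$. The ideal generated by the $\det\bar B$ contains $p^e$. ∎

# CHAPTER 3

# ELLIPTIC UNITS; EQUIVARIANT MAIN CONJECTURE

## 3.1 Elliptic units

Let $\mathfrak c\ne(1)$ be an ideal prime to $6$ and to $S$. For $E$ with complex multiplication by $\mathcal O_K$, let $\theta_E$ be Kato's function with divisor $\mathbf N\mathfrak c\,(0)-E[\mathfrak c]$ ([19], 1.3 and 15.4). It satisfies $g_*\theta_E=\theta_{E'}$ for isogenies $g$ prime to $\mathfrak c$. Unless stated otherwise we take $\mathfrak c=(c)$ with $c\in\mathbf Z$. Then $\theta_E$ is a unit on $E\setminus E[c]$ over any base.

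Let $\mathfrak n$ be a rigid ideal with support $S$. Put
$$\mathcal G=\mathrm{Gal}(K(\mathfrak np^\infty)/K),\qquad \Omega=\mathbf Z_p[[\mathcal G]],\qquad C=R\Gamma(G_S,\Omega(1)).$$
The $S$-units $\theta_{\mathbf C/\mathfrak n}(p^{-i})$ are norm compatible and define $z_{\mathfrak c}\in H^1(C)$. The element
$$z=(\mathbf N\mathfrak c-\sigma_{\mathfrak c}^{-1})^{-1}z_{\mathfrak c},$$
taken over the total ring of fractions, is independent of $\mathfrak c$ ([19], 15.6).

A character $\xi:\mathcal G\to R^\times$ gives a class $z_{\mathfrak c}(\xi)\in H^1_S(R(\xi)(1))$, which depends on $S$ but not on $\mathfrak n$. Adding a prime $v$ to $S$ multiplies it by $1-\xi(\sigma_v)$. If $(a,b)\ne(-1,-1)$, a split prime $\mathfrak c=(\alpha)$ with $\alpha\equiv1\bmod\mathfrak f$ makes $\mathbf N\mathfrak c-\lambda(\mathfrak c)^{-1}$ invertible in $F$. So $z(\lambda)\in H^1_S(V)$ is defined.

We use the following theorem of Johnson-Leung and Kings ([17], Theorem 5.2; see also [7]). It holds for all $p$.

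**(JLK)** *Let $\nu:\mathcal G\to\mathcal O^\times$ have finite order. Over the fraction field of $\mathcal O[[\Gamma]]$, the complex $R\Gamma(G_S,\mathcal O[[\Gamma]](\nu\kappa)(1))$ has cohomology only in degree one. The class $z(\nu\kappa)$ is an $\mathcal O[[\Gamma]]$-basis of its inverse determinant.*

It is stated there for minimal $S$. Enlarging $S$ changes both sides by the same Euler factors.

## 3.2 Independence modulo $p$

**Proposition 1.** *Let $\mathfrak p\mid p$, let $\mathfrak g$ be rigid and prime to $\mathfrak pc$, and let $\Delta$ be a finite subgroup of $\mathrm{Gal}(K(\mathfrak{gp}^\infty)/K)$. For large $i$, the $\Delta$-conjugates of $\theta_{\mathbf C/\mathfrak{gp}^i}(1)$ are linearly independent in $K(\mathfrak{gp}^i)^\times\otimes\mathbf F_p$.*

*Proof.* Let $(E,t)$ be the canonical model of $(\mathbf C/\mathfrak g,1)$ over $K(\mathfrak g)$. Let $\mathcal W$ be the ring of integers of the completed maximal unramified extension of $K_{\mathfrak p}$. Inertia above $\mathfrak p$ acts on the prime-to-$\mathfrak p$ torsion through $\mathcal O_K^\times$ and fixes $t$. So $E$ and its conjugates have good reduction over $\mathcal W$. The formal group $\hat E$ is a Lubin-Tate group with torsion $E[\mathfrak p^\infty]$ ([10], II.1).

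Let $e_i$ generate $E[\mathfrak p^i]$. Our unit is conjugate to $u_i=\theta_E(t+e_i)$, so we may work with $u_i$. Each $\delta\in\Delta$ induces an $\mathcal O_K$-linear isomorphism $a_\delta:E[\mathfrak p^\infty]\to E^\delta[\mathfrak p^\infty]$. It lies in $\mathrm{Hom}(E,E^\delta)\otimes_{\mathcal O_K}\mathcal O_{K,\mathfrak p}$, so it is an isomorphism of formal groups over $\mathcal W$. We have
$$\delta u_i=\theta_{E^\delta}(t^\delta+a_\delta e_i).$$

Suppose that $\prod_\delta(\delta u_i)^{n_\delta}$ is a $p$-th power for infinitely many $i$, for a fixed non-zero vector $(n_\delta)$ over $\mathbf F_p$. We may assume $n_1\ne0$.

We have $\mathcal W[e_i]/\mathfrak p=\bar{\mathbf F}_p[X]/X^{d_i}$ with $d_i\to\infty$. The logarithmic derivative on this ring is well defined modulo $X^{d_i-1}$ and kills $p$-th powers. Letting $i\to\infty$, we obtain on the reduction of $\hat E$
$$\sum_\delta n_\delta\, r_\delta\circ a_\delta=0,\qquad r_\delta=\frac{d\log\theta_{\bar E^\delta}(t^\delta+\cdot)}{\omega_\delta}. \tag{3.2.1}$$
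Here the $\omega_\delta$ are non-zero invariant differentials with $a_\delta^*\omega_\delta=\omega_1$.

Let $A$ be the Zariski closure of the image of the formal homomorphism $(a_\delta)$ in $\prod_\delta\bar E^\delta$. It is integral and stable under subtraction, so it is an abelian subvariety. By (3.2.1),
$$\sum_\delta n_\delta\,r_\delta\circ\mathrm{pr}_\delta=0\quad\text{on }A.$$
The function $r_1$ has a pole at $-t+w$ for each non-zero $w\in E[c]$. So some term with $\delta\ne1$ has a pole along a component of $\mathrm{pr}_1^{-1}(-t+w)$. For this $\delta$, the kernels of $\mathrm{pr}_1$ and $\mathrm{pr}_\delta$ have the same identity component.

Therefore a non-zero integer multiple of $a_\delta$ reduces to an isogeny $\bar E\to\bar E^\delta$. This isogeny commutes with $\mathcal O_K$. The field $K$ is its own commutant in $\mathrm{End}(\bar E)\otimes\mathbf Q$, also when $\bar E$ is supersingular. Hence $a_\delta\in\mathrm{Hom}(E,E^\delta)\otimes\mathbf Q$.

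Represent $\delta$ by a finite idele $x$. By the main theorem of complex multiplication, $E^\delta=\mathbf C/x^{-1}\mathfrak g$ and $\delta$ acts on torsion by $x^{-1}$. Thus $x_{\mathfrak p}\in K^\times$, and we may take $x_{\mathfrak p}=1$. The kernel of the Artin map is $K^\times U$, where $U$ consists of the unit ideles that are $1$ at $\mathfrak p$ and $1$ modulo $\mathfrak g$. Since $\delta$ has finite order, a power of $x$ lies in $K^\times U$, and so in $U$. Hence $x$ is a unit idele.

It follows that $a_\delta$ is an isomorphism $E\cong E^\delta$ carrying $x^{-1}t$ to $t^\delta$. Moreover $x^{-1}t\ne t$, because $\delta\neq1$. The poles of the $\delta$-term then lie over $-x^{-1}t+E[c]$. This set is disjoint from $-t+E[c]$ in $\bar E$, which is a contradiction. ∎

## 3.3 The main conjecture

**Theorem 1.** *For every $p$, the element $z$ is an $\Omega$-basis of $\det^{-1}_\Omega C$.*

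*Proof.* We follow the localization method of [6] and [17]. By (JLK), $z$ is a basis over the total ring of fractions. Since $\Omega$ is Cohen-Macaulay, it suffices to treat each prime $\mathfrak q$ of height one. If $p\notin\mathfrak q$, this is (JLK).

Let $p\in\mathfrak q$. Then $\mathfrak q$ is the kernel of $\bar\nu\kappa:\Omega\to k[[\Gamma]]$, where $\nu$ has finite order and $k$ is the residue field of $\mathcal O$. The element $c^2-\sigma_c^{-1}$ is not in $\mathfrak q$.

We claim that $z_c(\bar\nu\kappa)\ne0$. To show this we may enlarge $S$. Let $\Delta$ be the torsion subgroup of $\mathcal G$, and let $\mathfrak g$ be the prime-to-$\mathfrak p$ part of $\mathfrak np^e$. We may assume that $\mathfrak g$ is rigid. For large $e$ and $i$, the group $\Delta$ injects into $\mathcal G_i=\mathrm{Gal}(K(\mathfrak{gp}^i)/K)$, and $\bar\nu$ factors through $\mathcal G_i$. Push the class to $k[\mathcal G_i/\Delta]$ and restrict it to $K(\mathfrak{gp}^i)$. The coefficient of the identity is
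$$\sum_{\delta\in\Delta}\delta\,\theta_{\mathbf C/\mathfrak{gp}^i}(1)\otimes\bar\nu(\delta).$$
This is non-zero by Proposition 1, which proves the claim.

The module $H^1_S(k[[\Gamma]](\bar\nu\kappa)(1))$ is torsion free. Indeed, its $f$-torsion is the module of Galois invariants of $(k[[\Gamma]]/f)(\bar\nu\kappa)(1)$. These have finite length, and $k[[\Gamma]]/f$ has no non-zero submodule of finite length. So $z$ is non-zero over the residue field of $\mathfrak q$.

Apply Lemma 1 to the localization of $\mathcal O[[\Gamma]]$ at a uniformizer of $\mathcal O$. There (a) holds by (JLK), and (c) has just been proved, so (b) holds. Conditions (b) and (c) are insensitive to extension of the residue field, so both hold for $\Omega_{\mathfrak q}$. Lemma 1 now gives (a) for $\Omega_{\mathfrak q}$. ∎

# CHAPTER 4

# DUAL EXPONENTIAL MAP AND REGULATORS

In this chapter $\pm$ denotes a sign depending only on the infinity type.

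## 4.1 The critical case

**Theorem 2 (Kato).** *If $a<0\le b$, then $\exp^*z(\lambda)\in H$, and $\rho_\infty(\exp^*z(\lambda))=\pm L_S(\lambda,0)\gamma$.*

This is a statement about each field factor of $F$. For $b=0$ it is [19], Proposition 15.9. In general, $\lambda\mathbf N^{-b}$ has type $(a-b,0)$ and induces the representation of a CM newform of weight $b-a+1$. By [19], Lemma 15.11 and (15.16.1), the elliptic units give the zeta element of this form in the cyclotomic tower. The formula is then [19], Theorem 12.5(1), with $r=-a$. Chapter 5 of [13] contains a direct computation in class number one.

## 4.2 Moments

Let $A$ be a product of $d\le2$ curves $\mathbf C/\mathfrak a$. We take models over a ring of integers $\mathcal O_{L'}[1/N]$ with $pc\mid N$, call its spectrum $B$, and enlarge $L'$ and $N$ whenever convenient. Galois acts on $V_pA=K_p^d$ through a scalar character $\psi$. For $m,n\ge0$ put
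$$\mathbf H^d(m,n)=\varinjlim_B H^d(B,\Phi(\psi^m\bar\psi^n)(d)).$$
If $\xi$ is a Hecke character of type $(m,n)$, then $H^d_S(\Phi(\xi)(d))$ injects into $\mathbf H^d(m,n)$. For field extensions, use corestriction. Removing a prime $v$ is injective on $H^1$, and also on $H^2$ because $\xi(v)\mathbf Nv\ne1$.

Let $q>1$ be a power of $p$ with $q\equiv1\bmod c$. Let $U\subset A$ be open with $[q]^{-1}U\subset U$. Restriction followed by the trace defines an operator $[q]_*$ on the cohomology of $U$. Suppose $\Theta\in H^d(U,\mathbf Z_p(d))$ is fixed by $[q]_*$, and let $s$ be a torsion section of $U$.

The restrictions of $\Theta$ to the schemes $[q^i]^{-1}(s)$ are trace compatible. They give a class in $H^d(B,\mathbf Z_p[[X_s]](d))$, where $X_s=\varprojlim[q^i]^{-1}(s)$ is a coset of $T_pA$ in $V_pA$. Let $P:V_pA\to\Phi$ be a polynomial of bidegree $(m,n)$, meaning $P(\alpha x)=\alpha^m\bar\alpha^nP(x)$. Integrating $P$ gives a class
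$$\Theta(s,P)\in\mathbf H^d(m,n).$$
This construction takes external products to cup products. For an isogeny $g$, transitivity of traces gives
$$(g_*\Theta)(s,P)=\sum_{gs'=s}\Theta(s',P\circ g). \tag{4.2.1}$$

Let $\xi$ have type $(m,n)$ and modulus $\mathfrak n$. Decompose $\mathcal G$ into cosets of $1+\mathfrak n\mathcal O_{K,p}$. The symbol $\sigma_{\mathfrak b}$ carries $\theta_{\mathbf C/\mathfrak n}(p^{-i})$ to $\theta_{\mathbf C/\mathfrak{nb}^{-1}}(p^{-i})$. So in $\mathbf H^1(m,n)$ we have
$$z_c(\xi)=\sum_{\mathfrak b}\xi(\mathfrak b)\,\theta_{\mathbf C/\mathfrak{nb}^{-1}}(1,x^m\bar x^n), \tag{4.2.2}$$
where $\mathfrak b$ runs over the ray classes modulo $\mathfrak n$.

The right side makes sense for any rigid modulus of $\xi$. Apply (4.2.1) to $\mathbf C/v\mathfrak{nb}^{-1}\to\mathbf C/\mathfrak{nb}^{-1}$. It shows that replacing $\mathfrak n$ by $v\mathfrak n$ multiplies the sum by $1-\xi(v)$ if $v\nmid\mathfrak n$, and leaves it unchanged otherwise.

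## 4.3 The non-critical case

Let $r\ge1$. Let $t=t_1\tau+t_2$ be a non-zero torsion section of the universal curve $\mathbf C/(\mathbf Z\tau+\mathbf Z)$ over a modular curve $Y$. Beilinson constructed a class $\mathrm{Eis}(t)\in H^1_{\mathcal M}(Y,\mathrm{TSym}^rh_1(1))$. Kings ([21], Theorem 4.7.1; see also [22], Theorem 4.4.4) proved that, after scaling by a rational number independent of $p$,
$$\theta(t,P)=\pm(c^2-c^{-r})\,\rho_p(\mathrm{Eis}(t))(P) \tag{4.3.1}$$
for $P$ homogeneous of degree $r$ and $ct=t$. The moments on $Y$ are defined as in 4.2.

The next formula is due to Beilinson and Deninger [9]. We verify the constant, since it matters at every prime.

**Lemma 3.** *Put $Z(s)=\sum_{x\in(t_1,t_2)+\mathbf Z^2}P(x)\,|x_1\tau+x_2|^{-2s}$. Then $Z(0)=0$ and $\rho_\infty(\mathrm{Eis}(t))(P)=\pm Z'(0)$.*

*Proof.* Write $Z$ as the Mellin transform of a theta series. This shows, for any homogeneous $P$, that $Z(0)=0$ and that the only possible pole is at $2s=\deg P+2$.

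Put $w=x_1\tau+x_2$. We have $P(x)\equiv P(1,-\tau)x_1^r$ modulo $w$. It follows that
$$-\partial_\tau Z'(0)=P(1,-\tau)\,\mathcal E(\tau),\qquad \mathcal E=\sum x_1^{r+1}w^{-1}|w|^{-2s}\Big|_{s=0},$$
and that $\partial_{\bar\tau}\mathcal E=0$. Summing first over $x_2$ gives
$$\mathcal E(i\infty)=2\pi i\,\frac{B_{r+2}(t_1)}{r+2}\qquad(0\le t_1<1).$$

The regulator of $\mathrm{Eis}(t)$ is a real section $\varphi$ with $d\varphi=\omega+\bar\omega$. Here $\omega$ is the de Rham realization, a modular form of weight $r+2$. Its residues at the cusps are motivic, so they can be read off from (4.3.1).

On the Tate curve, $\theta(t)$ has order $\frac12(c^2B_2(t_1)-B_2(\{ct_1\}))$. The $r$-th moment of this Bernoulli measure is $(c^2-c^{-r})B_{r+2}(t_1)/(r+2)$. So $\omega$ and $\pm P(1,-\tau)\mathcal E\,d\tau$ have the same residue at every cusp. Their difference is a cusp form with exact real part, which is zero by Eichler-Shimura. Thus $\varphi\mp Z'(0)$ is a flat section, and it vanishes because $r\ge1$. ∎

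Now let $a,b\ge0$ and $r=a+b>0$. Let $(E,t)$ be the model of $(\mathbf C/\mathfrak f,1)$ over $K(\mathfrak f)$. Complex multiplications and isogenies cut $\mathcal N$ out of $\mathrm{Res}_{K(\mathfrak f)/K}\mathrm{TSym}^rh_1(E)\otimes F$ (see [9]). For a suitable $\gamma$, the projection is $\lambda(\mathfrak b)x^a\bar x^b$ on the Betti summand belonging to $\mathbf C/\mathfrak{fb}^{-1}$. Conjecture 1 does not depend on $\gamma$. Let $\zeta_0$ be the image of $\mathrm{Eis}(t)$ under this projection, and put $H=F\zeta_0$.

**Proposition 2.** *Put $\zeta=\prod_{v\in S,\,v\nmid\mathfrak f}(1-\lambda(v))\,\zeta_0$. Then $\rho_\infty(\zeta)=\pm L_S'(\lambda,0)\gamma$ and $\rho_p(\zeta)=\pm z(\lambda)$.*

*Proof.* The integral ideals in the ray class of $\mathfrak b$ are the $x\mathfrak b$ with $x\in1+\mathfrak{fb}^{-1}$. So the first formula follows from Lemma 3. Rescaling the absolute value has no effect, as $Z(0)=0$. The second follows from (4.3.1), (4.2.2) and the rule for changing the modulus. ∎

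# CHAPTER 5

# CUP PRODUCTS OF ELLIPTIC UNITS

**Theorem 3.** *Let $\xi_1,\xi_2$ be $\Phi$-valued Hecke characters unramified outside $S$. Suppose their types lie in $\mathbf Z_{\ge0}^2$ and add up to $(m,n)$ with $m\ne n$. Suppose that some prime $\mathfrak r\nmid p$ divides each conductor exactly once. Then $z_c(\xi_1)\cup z_c(\xi_2)=0$ in $H^2_S(\Phi(\xi_1\xi_2)(2))$.*

Choose a common modulus $\mathfrak n=\mathfrak{mr}$, with $\mathfrak m$ rigid and prime to $\mathfrak r$. Group the terms of (4.2.2) by their classes modulo $\mathfrak m$. This writes $z_c(\xi_i)$ as a linear combination of classes
$$\sum_{0\ne w\in E_i[\mathfrak r]}f_i(w)\,\theta_{E_i}(t_i+w,P_i),\qquad \sum_w f_i(w)=0, \tag{5.0.1}$$
where $t_i$ has annihilator $\mathfrak m$. The sum of $f_i$ is zero because $\xi_i$ is ramified at $\mathfrak r$. We show that two such classes have cup product zero in $\mathbf H^2(m,n)$.

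## 5.1 Classes on an abelian surface

Put $A=E_1\times E_2=\mathbf C^2/\Lambda$ and $t=(t_1,t_2)$. A line $\ell\subset K^2$ defines an elliptic curve $A_\ell\subset A$ and a divisor $D_\ell=A_\ell+A[c]$. Let $\ell_1,\ell_2$ be the coordinate axes. We use three sets.

- $\mathcal C$ consists of the lines $\ell$ with $A_\ell[c\mathfrak m]=A_{\ell_i}[c\mathfrak m]$ for $i=1$ or $i=2$.
- $\Sigma$ consists of the injective $\mathcal O_K$-endomorphisms of $\Lambda$ congruent to $1$ modulo $c\mathfrak m$.
- $\mathcal T$ consists of the torsion points whose $c\mathfrak m$-primary part is $t$.

The monoid $\Sigma$ preserves $\mathcal C$, and $g^{-1}\mathcal T=\mathcal T$ for $g\in\Sigma$. Since $t_1$ and $t_2$ are non-zero, $\mathcal T$ does not meet $D_\ell$ for $\ell\in\mathcal C$.

Let $\alpha_i$ be the divisor of $\theta_{E_i}$. If $\ell\in\mathcal C$ is congruent to $\ell_1$, define a function on $D_\ell$ by
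$$\vartheta_\ell(x+w)=\theta_{A_\ell}(x)^{\alpha_2(w)}\qquad(x\in A_\ell,\ w\in E_2[c]).$$
Make the symmetric definition if $\ell$ is congruent to $\ell_2$. In both cases the divisor of $\vartheta_\ell$ is $\alpha_1\times\alpha_2$. We have $[q]_*\vartheta_\ell=\vartheta_\ell$, and $g_*\vartheta_\ell=\vartheta_{g\ell}$ for $g\in\Sigma$.

**Lemma 4.** *Let $D$ be a finite union of at least two divisors $D_\ell$ with $\ell\in\mathcal C$, and let $U=A\setminus D$. Let $\ell,\ell'$ be among these lines. Over a small enough $B$, there is a unique $[q]_*$-fixed class $\Theta_{\ell,\ell'}\in H^2(U,\mathbf Z_p(2))$ with residue $\vartheta_{\ell'}-\vartheta_\ell$.*

*Proof.* Let $Z$ be the union of the pairwise intersections of the $D_\ell$. It contains $A[c]$, and we may assume it is finite étale over $B$. With coefficients $\mathbf Z/p^e$, purity gives exact sequences of finite groups
$$H^2(A,(2))\to H^2(U,(2))\to H^1(D\setminus Z,(1))\to H^3(A\setminus Z,(2)),$$
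$$H^3(A,(2))\to H^3(A\setminus Z,(2))\to H^0(Z).$$
The composite $H^1(D\setminus Z,(1))\to H^0(Z)$ is the total divisor, up to sign.

The operator $[q]_*$ acts on these sequences. It is $q^{4-j}$ on the geometric cohomology of $A$ in degree $j$. By the Leray spectral sequence it is nilpotent on $H^2(A,(2))$ and $H^3(A,(2))$.

Pass to the direct summands on which $[q]_*$ is invertible. There the residue map identifies $H^2(U,(2))$ with the classes of total divisor zero. The class $\vartheta_{\ell'}-\vartheta_\ell$ is fixed and has total divisor zero, so it has a unique fixed preimage. Take the limit over $e$. ∎

By uniqueness, these classes are compatible with enlarging $D$. Comparing residues, we also get
$$\Theta_{\ell,\ell'}+\Theta_{\ell',\ell''}=\Theta_{\ell,\ell''},\qquad g_*\Theta_{\ell,\ell'}=\Theta_{g\ell,g\ell'}\ \ (g\in\Sigma),\qquad \Theta_{\ell_1,\ell_2}=\pm\theta_{E_1}\boxtimes\theta_{E_2}. \tag{5.1.1}$$

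## 5.2 Bianchi modular symbols

Fix a linear form $h$ on $\mathbf H^2(m,n)$. Let $\mathcal V=\mathrm{Sym}^m\otimes\overline{\mathrm{Sym}}{}^n$ be the dual of the space of polynomials of bidegree $(m,n)$. For $s\in\mathcal T$ and $\ell,\ell'\in\mathcal C$, let $\Psi_s(\ell,\ell')\in\mathcal V$ be the functional $P\mapsto h(\Theta_{\ell,\ell'}(s,P))$. By (4.2.1) and (5.1.1),
$$\Psi_s(g\ell,g\ell')=\sum_{gs'=s}g\,\Psi_{s'}(\ell,\ell')\qquad(g\in\Sigma). \tag{5.2.1}$$

Let $\Pi\subset\Sigma\cap SL(\Lambda)$ be a congruence subgroup fixing $s$. Then $g\mapsto\Psi_s(\ell,g\ell)$ is a cocycle on $\Pi$. Its class $[\Psi_s]\in H^1(\Pi,\mathcal V)$ does not depend on $\ell$.

For any line $\ell$, let $N_\ell\subset SL_2(K)$ be the unipotent group fixing $\ell$, and choose a splitting $A=A_\ell\times A'$. We need one observation.

**(T)** *Let $s\in\mathcal T$, and let $\mathfrak q\nmid c\operatorname{Ann}(s)$ be prime. Let $w\in A_\ell[\mathfrak q]$ and $0\ne w'\in A'[\mathfrak q]$. Then some element of $N_\ell\cap\Sigma$ sends $s+w'$ to $s+w+w'$.*

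Indeed, $c\operatorname{Ann}(s)\mathrm{Hom}(A',A_\ell)$ surjects onto $\mathrm{Hom}_{\mathcal O_K}(A'[\mathfrak q],A_\ell[\mathfrak q])$.

**Lemma 5.** $[\Psi_s]=0$.

*Proof.* Since $m\ne n$, the interior cohomology of $\Pi$ with coefficients in $\mathcal V$ vanishes ([14], §3; [3], II.6.12). That is, a class in $H^1(\Pi,\mathcal V)$ is zero if its restriction to every $\Pi\cap N_\ell$ is zero.

Fix any line $\ell$, not necessarily in $\mathcal C$. All lattices in $N_\ell$ have the same cohomology with coefficients in $\mathcal V$, namely that of the Lie algebra. Call the group in degree one $\mathcal H$, and let $\delta(s)\in\mathcal H$ be the restriction of $[\Psi_s]$.

The stabilizer of $\ell$ acts on $\mathcal H$, and $N_\ell$ acts trivially. By the Künneth formula $\mathcal H$ is a sum of two lines. Relative to $A=A_\ell\times A'$, the element $\mathrm{diag}(u_1,u_2)$ acts on them by
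$$u_1^{-1}u_2^{m+1}\bar u_1^{\,n}\qquad\text{and}\qquad u_1^m\,\bar u_1^{-1}\bar u_2^{\,n+1}. \tag{5.2.2}$$
If $g\in\Sigma$ stabilizes $\ell$, then (5.2.1) gives $g^{-1}\delta(s)=\sum_{gs'=s}\delta(s')$.

Choose a prime element $\pi\equiv1\bmod c\operatorname{Ann}(s)$. Put $g_1=\mathrm{diag}(\pi,1)$ and $g_2=\mathrm{diag}(1,\pi)$. Then $g_1^{-1}\delta(s)$, $g_2^{-1}\delta(s)$ and $(g_1g_2)^{-1}\delta(s)$ are the sums of $\delta$ over $s+A_\ell[\pi]$, $s+A'[\pi]$ and $s+A[\pi]$ respectively. By (T), $\delta(s+w+w')=\delta(s+w')$ whenever $w'\neq0$. Hence
$$(g_1g_2)^{-1}\delta(s)=g_1^{-1}\delta(s)+\pi\bar\pi\,(g_2^{-1}-1)\delta(s),$$
which says that
$$(g_1^{-1}-\pi\bar\pi)(g_2^{-1}-1)\,\delta(s)=0 .$$
Both factors are invertible on $\mathcal H$ by (5.2.2), since $m,n\ge0$. So $\delta(s)=0$. ∎

*Proof of Theorem 3.* The group $\Pi$ has no invariants in $\mathcal V$. By Lemma 5, for each $\ell\in\mathcal C$ there is a unique $v_s(\ell)\in\mathcal V$ with
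$$\Psi_s(\ell,g\ell)=(g-1)v_s(\ell)\qquad(g\in\Pi).$$
It does not change when $\Pi$ shrinks. Uniqueness gives
$$\Psi_s(\ell,\ell')=v_s(\ell')-v_s(\ell),\qquad v_{gs}(g\ell)=g\,v_s(\ell)\quad(g\in\Sigma\cap SL(\Lambda)).$$

The vector $v_s(\ell)$ is fixed by $\Pi\cap N_\ell$, and hence by all of $N_\ell$. So $v_{gs}(\ell)=v_s(\ell)$ for $g\in N_\ell\cap\Sigma$.

Take $s=t+(w_1,w_2)$ with $0\ne w_i\in E_i[\mathfrak r]$. By (T), $v_s(\ell_1)$ does not depend on $w_1$, and $v_s(\ell_2)$ does not depend on $w_2$. Since each $f_i$ has sum zero,
$$\sum_{w_1,w_2}f_1(w_1)f_2(w_2)\,\Psi_{t+(w_1,w_2)}(\ell_1,\ell_2)=0 .$$
Evaluate this at $P_1\otimes P_2$. By (5.1.1), $h$ kills the cup product of the two classes (5.0.1). As $h$ was arbitrary, the theorem follows. ∎

# CHAPTER 6

# SHAFAREVICH-TATE GROUP

## 6.1 Vanishing in the non-critical case

**Theorem 4.** *Let $\lambda$ be a $\Phi$-valued Hecke character of type $(a,b)$ with $a,b\ge1$. Then $H^2_S(\Phi(\lambda)(1))=0$.*

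*Proof.* If $a=b$, then $\lambda\varepsilon$ is a finite order twist of $\varepsilon^{a+1}$. The statement is then the theorem of Borel and Soulé (see [30], VI.8). So let $a\ne b$.

By 4.2 we may enlarge $S$. We arrange that $\mathcal O_{K,S}$ is principal, and that $S$ contains a prime $\mathfrak r\nmid p\mathfrak f$ with $\mathbf N\mathfrak r>7$. Choose a character $\chi_1:G_S\to\mathcal O^\times$ of conductor exponent one at $\mathfrak r$, and put $\chi_2=\lambda\varepsilon/\chi_1$.

Suppose the theorem fails. The character $\lambda$ is non-trivial on every $G_v$, so the local $H^2$ vanish. By Poitou-Tate duality there is $y\in H^1_S(\mathcal O(\lambda^{-1}))$ of infinite order which is trivial at all $v\in S$.

*Step 1: choices.* Let $\mathcal K$ be generated over $K$ by all $p$-power roots of $S$-units. Its maximal abelian subextension is finite over $K(\mu_{p^\infty})$. So some $g\in G_S$ fixes $\mathcal K$ and has non-trivial image in $\Gamma$.

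Twist $\chi_1$ by a character of $\Gamma$ outside a proper closed subset. By (JLK) we may then assume the following.

- $H^2_S$ is finite for each of $\mathcal O(\chi_1)$, $\mathcal O(\chi_2)$ and $\mathcal O(\chi_1\lambda^{-1})$.
- $\chi_1(g)\ne1$ and $\chi_2(g)\ne1$.
- The characters $\chi_1,\chi_2,\lambda^{-1}$ are distinct.

The class $y$ defines an extension
$$0\to\mathcal O(\chi_1\lambda^{-1})\to W\to\mathcal O(\chi_1)\to0 .$$
It has $G_v$-retractions $s_v:W\to\mathcal O(\chi_1\lambda^{-1})$ for $v\in S$. For $v\notin S$, retractions exist after inverting $p$, since $\lambda(v)\ne1$. Put $W^*=\mathrm{Hom}(W,\mathcal O(1))$. The Tate dual of $\chi_1\lambda^{-1}$ is $\chi_2$, so we have transposed maps $s_v^*:\mathcal O(\chi_2)\to W^*$. Note that $g-1$ is invertible on $W[1/p]$ and on $W^*[1/p]$.

*Step 2: an orthogonality relation.* Let $S'\supset S$, and let $\phi:G_{S'}\to\mathbf Z/p^i$ be a homomorphism trivial on $G_v$ for all $v\in S$. Put $R=\mathcal O[[\Gamma\times\mathbf Z/p^i]]$, and let $\eta:G_{S'}\to R^\times$ be given by $(\kappa,\phi)$. We claim that the cup product
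$$H^1_{S'}(R(\chi_1\eta))\times H^1_{S'}(R(\chi_2\eta^{-1}))\to H^2_{S'}(R(\lambda\varepsilon))[1/p] \tag{6.1.1}$$
is zero.

The target is free over $R[1/p]$. By (JLK), each factor is generated by its class $z_c$ over the total ring of fractions. So it suffices to treat these two classes. The points of $R$ at which $\chi_1\varepsilon^{-1}\eta$ has finite order are Zariski dense. At such a point, $\chi_2\varepsilon^{-1}\eta^{-1}$ has type $(a-1,b-1)$, and the product vanishes by Theorem 3. This proves the claim.

Now let $X\in H^1_{S'}(W\otimes R(\eta))$ and $X_2\in H^1_{S'}(R(\chi_2\eta^{-1}))$. By (6.1.1), $X_2\cup X$ comes from a class in $H^2_{S'}(R(1))[1/p]$. The local components of that class are $X_2\cup s_vX$, and their invariants add up to zero. For $v\in S'\setminus S$, the module $H^1(K_v,R(\chi_2\eta^{-1}))$ is $R$-torsion, because $v$ has infinite decomposition group in $\Gamma$. So these primes contribute nothing, and
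$$\sum_{v\in S}\mathrm{inv}_v(X_2\cup s_vX)=0\quad\text{in }R. \tag{6.1.2}$$

Take $S'=S$ and $i=0$, and use Lemma 2. We find
$$\sum_{v\in S}\mathrm{inv}_v(x_2\cup s_vx)=0\quad\text{for all }x\in H^1_S(W),\ x_2\in H^1_S(\mathcal O(\chi_2)). \tag{6.1.3}$$

*Step 3: a representation of rank four.* We first work over $\Phi$. By the Euler characteristic there are non-zero classes $x_1\in H^1_S(\Phi(\chi_1))$ and $x_2\in H^1_S(\Phi(\chi_2))$. Since $H^2_S(\Phi(\chi_1\lambda^{-1}))=0$, the class $x_1$ lifts to a class $x$ for $W$. For the same reason, by duality, $x_2$ is not locally trivial on $S$.

By (6.1.3) and Poitou-Tate duality, the family $(s_vx)_{v\in S}$ is global. Subtracting, we may assume $s_vx=0$. Likewise $(s_v^*x_2)_{v\in S}$ comes from a global class $x^*$ for $W^*$. Its image in $H^1_S(\Phi(\chi_2))$ has the same localizations as $x_2$, so it is non-zero.

After scaling, the classes $x,x^*,x_2$ are integral, and they satisfy integrally
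$$s_vx=0,\qquad x^*|_{G_v}=s_v^*x_2\qquad(v\in S). \tag{6.1.4}$$
After further scaling we may choose cocycles with $x(g)=x^*(g)=0$.

By (6.1.4), $x^*\cup x\in H^2_S(\mathcal O(1))$ is locally trivial, hence zero. Choose a cochain $w$ with $dw=-x^*\cup x$. Then
$$\rho(\sigma)=\begin{pmatrix}\varepsilon(\sigma)&x^*(\sigma)\circ\sigma&w(\sigma)\\0&\sigma|_W&x(\sigma)\\0&0&1\end{pmatrix}$$
is an upper triangular representation of $G_S$ of rank four.

We claim that we may assume $w(g)\ne0$. On the closed commutator subgroup $G'$ of $G_S$, the three superdiagonal entries of $\rho$ are homomorphisms. They are the restrictions of non-zero classes for the characters $\chi_2,\lambda^{-1},\chi_1$. They are non-zero, because $H^1(G_S^{ab},\Phi(\chi))=0$ for $\chi\ne1$. They are linearly independent, because conjugation acts on them by distinct characters.

For $\sigma_1,\sigma_2,\sigma_3\in G'$, the matrix $\rho([[\sigma_1,\sigma_2],\sigma_3])$ differs from $1$ only in the corner. The corner entry is a non-zero trilinear form in the superdiagonals of the $\rho(\sigma_i)$, and these superdiagonals span $\Phi^3$. So some triple commutator $\tau$ has $w(\tau)\ne0$. It fixes the metabelian extension $\mathcal K$. Replacing $g$ by $g\tau$ if necessary proves the claim, and preserves all other properties of $g$.

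*Step 4: an auxiliary prime.* Let $i$ be large. By Chebotarev's theorem, choose $\mathfrak l\notin S$ with a Frobenius element that agrees with $g$ under $\rho\bmod p^i$ and on the $p^i$-th roots of all $S$-units. Put $S'=S\cup\{\mathfrak l\}$.

Then $\mathbf N\mathfrak l\equiv1\bmod p^i$, and all $S$-units are $p^i$-th powers modulo $\mathfrak l$. Since $\mathcal O_{K,S}$ is principal, class field theory gives $\phi:G_{S'}\to\mathbf Z/p^i$ which is trivial on $G_v$ for $v\in S$ and surjective on inertia at $\mathfrak l$.

The localization sequence gives
$$\#H^2_{S'}(W)\le\#H^2_S(W)\cdot\#\,W/(g-1)W,$$
and similarly for $\mathcal O(\chi_2)$. By Lemma 2 there is $e$, independent of $i$, such that $p^ex$ and $p^ex_2$ lift to classes $X$ and $X_2$ as in Step 2.

Specialize along the map $R\to(\mathcal O/p^i)[T]/(T^2)$ that sends $\eta$ to $1+T\phi$. We obtain cocycles $p^ex+Tx'$ and $p^ex_2+Tx_2'$, where
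$$dx'=-p^e\phi\cup x .$$
For $v\in S$, both $x'$ and $x_2'$ are cocycles on $G_v$. Take the coefficient of $T$ in (6.1.2) and use (6.1.4). This gives
$$p^e\sum_{v\in S}\mathrm{inv}_v(x^*\cup x')=0\quad\text{in }\mathcal O/p^i. \tag{6.1.5}$$

*Step 5: reciprocity.* Define a cochain by $u(\sigma)=x'(\sigma)-p^e\phi(\sigma)x(\sigma)$. Then $du=p^ex\cup\phi$. Hence
$$\omega=x^*\cup u-p^e\,w\cup\phi$$
is a $2$-cocycle of $G_{S'}$ with values in $(\mathcal O/p^i)(1)$. Its local invariants add up to zero.

At $v\in S$, $\omega$ equals $x^*\cup x'$. On $G_{\mathfrak l}$, the representation $\rho\bmod p^i$ takes values in the powers of $\rho(g)$. So $x^*$ vanishes there, and $w$ is the unramified homomorphism sending Frobenius to $w(g)$. Since $\phi$ is totally ramified at $\mathfrak l$, the invariant of $\omega$ at $\mathfrak l$ is a unit times $p^ew(g)$.

Together with (6.1.5), this gives $p^{2e}w(g)\equiv0\bmod p^i$. Letting $i\to\infty$ contradicts $w(g)\neq0$. ∎

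## 6.2 Completion of the proof

*Proof of the Main Theorem.* By Theorem 2 or Proposition 2, part (i) holds with an element $\zeta$ that corresponds to $\pm z(\lambda)$. The sign is the same in all factors of $F$.

Choose $\mathfrak n$ divisible by $\mathfrak f$, and choose $\mathfrak c$ with $\mathbf N\mathfrak c-\lambda(\mathfrak c)^{-1}$ invertible in $F$. The character $\lambda$ defines a homomorphism $\Omega\to\mathfrak A$. Let $\mathfrak q$ be the kernel of its composite with the projection to one field factor of $F_p$.

We apply Lemma 1 to $z\in H^1(C_{\mathfrak q})$. The condition on $H^0$ holds because $\lambda\varepsilon\ne1$. Condition (a) is Theorem 1. In case (A), Theorem 2 gives (c). In case (B), Theorem 4 gives (b). In both cases
$$C_{\mathfr q}\simeq\Omega_{\mathfrak q}z[-1].$$
Thus $R\Gamma(G_S,V)$ is concentrated in degree one, where it is free on $z(\lambda)$. This proves (ii).

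Finally, $C\otimes^{\mathbf L}_\Omega\mathfrak A=R\Gamma(G_S,\mathfrak A(\lambda)(1))$. So the basis $z$ of Theorem 1 specializes to an $\mathfrak A$-basis of the inverse determinant of this complex. By the displayed isomorphism, its image in $H^1_S(V)$ is $z(\lambda)$. This proves (iii). ∎

*Proof of Corollary 1.* The motive $\mathcal M_{k,j}\otimes K$ is the Weil restriction of the motive $M$ attached to $\lambda=\psi^{-k}\bar\psi^j$. Put $G=\mathrm{Gal}(LK/K)\subset\mathfrak G$. The Main Theorem gives the conjecture for $M$ over $LK$ with coefficients in $\mathcal O_K[G]$. Extend coefficients along $\mathcal O_K[G]\to\mathcal O_K[\mathfrak G]$ ([5], Theorem 4.1) and apply Shapiro's lemma. This gives the conjecture for $\mathcal M_{k,j}\otimes K$ over $L$, with coefficients in $\mathcal O_K[\mathfrak G]$.

It remains to descend to $\mathbf Z[\mathfrak G]$. Rationality descends because $K\cap\mathbf R=\mathbf Q$. The obstruction at $p$ is the class of a central unit of $\mathbf Q_p[\mathfrak G]$ modulo reduced norms from $\mathbf Z_p[\mathfrak G]^\times$. We have shown that this unit is a reduced norm from $\mathcal O_{K,\mathfrak p}[\mathfrak G]^\times$, where $\mathfrak p\mid p$.

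If $\mathfrak G$ is abelian, the unit therefore lies in $\mathbf Z_p[\mathfrak G]^\times$. In the other cases $K_{\mathfrak p}/\mathbf Q_p$ is tame. Taylor's fixed point theorem ([29], Chapter 8) then says that a Galois invariant reduced norm from $\mathcal O_{K,\mathfrak p}[\mathfrak G]^\times$ is a reduced norm from $\mathbf Z_p[\mathfrak G]^\times$. ∎

*Remark 1.* The types $a,b\le-2$, and the critical types with $a+b=0$, are dual to types treated here. Passing to them is a matter of the local $\varepsilon$-conjecture, which we have not considered.

*Remark 2.* Let $a\ge1$ and $b=0$. The proof above shows that Conjecture 1 holds at $p$ if and only if $H^2_S(V)=0$. We cannot prove this vanishing in general, since Theorem 3 would be needed with $n=-1$.

For fixed $p$ and $\mathfrak f$, however, there are only finitely many exceptional characters. Choose a Hecke character $\mu$ of modulus $\mathfrak f$ and type $(h,0)$, with $h>0$, whose Galois character is $1$ modulo $p^2$. The characters in question fall into finitely many families $\lambda\mu^n$. In each family, the $n$ with $H^2_S(\Phi(\lambda\mu^n)(1))\ne0$ are the common zeros of finitely many analytic functions on $\mathbf Z_p$. By case (A), very negative integers are not among these zeros. So the zeros are finite in number.
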